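\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ncl}[1]{\langle\!\langle #1 \rangle\!\rangle}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\supp}{supp}

\title[One-relator products of cyclic groups]{One-relator products of cyclic groups: generators and subgroups of finite index}
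\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be the quotient of a free product of $n$ nontrivial cyclic groups by the normal closure of one element. Howie's solution of the Scott--Wiegold problem says that $G$ is nontrivial when $n \geq 3$. We prove that $G$ cannot be generated by fewer than $n - 2$ elements, and that the same is true of some finite quotient of $G$. In particular, the rank of a group of F-type on $n$ generators lies between $n - 2$ and $n$. We also prove that a finite-index subgroup of $G$ maps onto $\zz$ if $n \geq 4$, and onto a nonabelian free group if $n \geq 5$. All three bounds are sharp. The orders of the factors are arbitrary, and the relator need not be a proper power.
\end{abstract}

\maketitle

\section{Introduction} \label{sec 1}

The subject of this paper is the amount of collapse that a single relation can cause in a free product. A \emph{one-relator product of $n$ cyclic groups} is a group of the form
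\begin{equation} \label{eq G}
G = (C_1 * \dots * C_n) / \ncl{w} = \langle a_1, \dots, a_n \mid a_1^{m_1}, \dots, a_n^{m_n}, W \rangle,
\end{equation}
where $C_i = \langle a_i \rangle$ has order $m_i \in \{2, 3, \dots, \infty\}$ and $W$ is a word representing the element $w$ of $\Gamma := C_1 * \dots * C_n$. (The relator $a_i^{m_i}$ is omitted when $m_i = \infty$.) This class contains the finitely generated one-relator groups, the cocompact Fuchsian groups and the generalized triangle groups.

We write $d(H)$ for the \emph{rank} of a group $H$, that is, its least number of generators. Grushko's theorem gives $d(\Gamma) = n$. When $\Gamma$ is free, abelianizing shows that $d(G) \geq n - 1$. Torsion allows a larger drop: if $m_1$ and $m_2$ are finite and coprime, the relation $a_1 a_2 = 1$ kills both $C_1$ and $C_2$. Moreover, when the orders are pairwise coprime, $G$ can be perfect however large $n$ is, and then abelianizing gives no information.

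\subsection{One-relator products and their ranks} \label{sec 1 background}

Scott and Wiegold asked, in Problem 5.53 of the Kourovka Notebook, whether $G$ can be trivial when $n = 3$. Howie \cite{howie} proved that it cannot, using an equivariant degree argument to construct representations in $\SO(3)$. Chinyere and Howie \cite[Theorem 1.2]{chinyere} later showed that all three factors embed in $G$ provided that no exponent sum of $W$ vanishes modulo the corresponding order. Gordon has conjectured that a one-relator product of any three nontrivial groups is nontrivial. Chen and Lodha \cite{chenlodha} prove nontriviality for two left-orderable factors, and their introduction surveys this circle of problems.

More is known for special relators. When $W$ is a proper power, representations in $\SO(3)$ or $\mathrm{PSL}_2(\cc)$ were constructed by Boyer \cite{boyer}, by Baumslag, Morgan and Shalen \cite{bms}, and by Fine, Howie and Rosenberger \cite{fhr}; the resulting theory is presented in \cite{fr}. The ranks of Fuchsian groups were found by Peczynski, Rosenberger and Zieschang \cite{prz} using Nielsen's method. For $W = a_1 \cdots a_n$ the rank of the Fuchsian group is $n - 1$, except when $n$ is even, one order is odd and the others equal $2$. In that case it is $n - 2$. So one relation can save two generators without killing anything in the factors.

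Fine and Rosenberger generalized Fuchsian groups to the \emph{groups of F-type}, which are the groups (\ref{eq G}) with
\begin{equation} \label{eq F-type}
W = U(a_1, \dots, a_r) \, V(a_{r + 1}, \dots, a_n)
\end{equation}
for cyclically reduced words $U, V$ of infinite order in $\Gamma$; see \cite{fr} and the survey \cite{frw}. The estimate $n - 2 \leq d(G) \leq n$ for this class has, to our knowledge, stood as a conjecture of theirs.

We use the following terminology throughout.

\begin{dfn} \label{dfn basic}
With $G$ as in (\ref{eq G}), let $e_i \in \zz$ be the exponent sum of $a_i$ in $W$. The \emph{support} of $w$ is
\begin{equation*}
\supp(w) = \{i \mid a_i^{e_i} \neq 1 \text{ in } C_i\}.
\end{equation*}
For any group $H$, we write $\hat{d}(H)$ for the supremum of $d(Q)$ over the finite quotients $Q$ of $H$, so that $\hat{d}(H) \leq d(H)$. We call $H$ \emph{large} if it has a finite-index subgroup which maps onto a nonabelian free group.
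\end{dfn}

\subsection{Our main results} \label{sec 1 results}

Howie's theorem suggests that one relation can never remove more than two factors' worth of a free product. We consider two precise forms of this idea.

\begin{question} \label{question rank}
Does every one-relator product of $n$ cyclic groups have rank at least $n - 2$?
\end{question}

\begin{question} \label{question large}
For which $n$ is every one-relator product of $n$ cyclic groups infinite? For which $n$ is every such group large?
\end{question}

For $n = 3$, Question \ref{question rank} is the Scott--Wiegold problem, and for relators of the form (\ref{eq F-type}) it is the rank problem for groups of F-type. Our main result, Theorem \ref{thm rank}, answers it for every $n$ and every relator, in the stronger form
\begin{equation*}
\hat{d}(G) \geq n - 2.
\end{equation*}
When the orders are prime, the theorem improves this to $n - 1$ outside of two explicit patterns of exponent sums. As an application, we show that if surgery on a knot in a closed $3$-manifold $M$ produces $n$ summands with nontrivial first homology, then $\pi_1(M)$ has rank at least $n - 2$ (Corollary \ref{cor surgery}).

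Theorem \ref{thm large} answers Question \ref{question large}: the conditions are $n \geq 4$ and $n \geq 5$ respectively. In fact, for $n = 4$ the group $G$ always has a finite-index subgroup mapping onto $\zz$, and it is large unless at least two of the factors have order $2$.

The lower bound on the rank and both thresholds hold equally for any factors which have nontrivial cyclic quotients (Remark \ref{rmk quotients}). We do not prove Gordon's conjecture for perfect factors, and we do not treat more than one relator.

\subsection{Outline of the paper} \label{sec 1 outline}

We bound the rank from below by counting cocycles. This is a classical device, which Lustig and Moriah \cite{lustig} use in the language of Fox derivatives. To obtain a sharp bound from it, we need a $G$-module on which the operators $1 + a_i + \dots + a_i^{m_i - 1}$ vanish for almost all $i$. The natural module of $\SO(3)$ is unsuitable, because every rotation fixes a line.

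In \S\ref{sec 2} we therefore adapt Howie's degree argument so that it solves $W = 1$, rather than $W = \pm 1$, in the group $\SU(2)$, whose nontrivial elements have no fixed vectors. In \S\ref{sec 3} we combine these representations with characters in positive characteristic to prove the rank bound. In \S\ref{sec 4} we count homology classes in finite-index subgroups, deduce largeness from a criterion of Lackenby \cite{lackenby}, and end with examples which show that our bounds are sharp.

\section{Preliminaries on words in the unit quaternions} \label{sec 2}

Let $S^3 \cong \SU(2)$ be the group of unit quaternions, so that $S^3 / \{\pm 1\} \cong \SO(3)$. Let $E \cong \rr^3$ be the space of pure quaternions, with closed unit ball $B$ and unit sphere $S^2$. For $u \in S^2$ and $\theta \in \rr$ we have $\exp(\theta u) = \cos\theta + u \sin\theta$. As a matrix in $\SU(2)$, this element has eigenvalues $\exp(\pm\theta\qi)$. For $x \in \rr$, we write $\|x\| \in [0, \pi]$ for the distance from $x$ to $2\pi\zz$.

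\subsection{Equivariant maps of the $3$-sphere} \label{sec 2 equivariant}

The circle $T = \{\exp(t\qi) \mid t \in \rr\}$ acts on the quaternions by conjugation, with $\exp(t\qi)$ sending $z_1 + z_2\qj$ to $z_1 + \exp(2t\qi) z_2\qj$ for $z_1, z_2 \in \cc$. The word \emph{equivariant} will always refer to this action, or to the diagonal action on a product. The fixed sets in $S^3$ and in $E$ are $T$ and $\rr\qi$ respectively. Multiplication, inversion and $\exp : E \to S^3$ are equivariant.

The following is a standard fact about equivariant degrees, whose short proof we include.

\begin{lemma} \label{lemma degree}
A continuous equivariant map $g : S^3 \to S^3$ has the same degree as its restriction $T \to T$.
\end{lemma}

\begin{proof}
The set $D = \{z + r\qj \in S^3 \mid z \in \cc, \ r \geq 0\}$ is a closed $2$-disc with boundary $T$, and it meets every orbit exactly once. The stabilizer of a point outside $T$ is $\{\pm 1\}$, which acts trivially everywhere. Hence every homotopy of maps of pairs $(D, T) \to (S^3, T)$ extends uniquely to an equivariant homotopy of maps $S^3 \to S^3$. The extension is continuous because $T \times D \times [0, 1] \to S^3 \times [0, 1]$ is a quotient map.

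Since $\pi_2(S^3) = 0$, two maps $(D, T) \to (S^3, T)$ with the same degree on $T$ are homotopic as maps of pairs. So if $g$ has degree $k$ on $T$, it is homotopic to the equivariant map $q \mapsto q^k$, which has degree $k$ on $S^3$.
\end{proof}

\subsection{Solving an equation in prescribed conjugacy classes} \label{sec 2 solving}

The idea of detecting solutions from the values of a word at the fixed points of $T$ is due to Howie \cite{howie}. We need a version which controls the sign of the value of the word.

\begin{prop} \label{prop solving}
Let $W$ be a word in $n \geq 2$ letters with exponent sums $e_1, \dots, e_n$. Let $\theta_1, \dots, \theta_n \in \rr$ and $\lambda \in \{0, \pi\}$, and put $\varphi_i = e_i\theta_i$. For $\epsilon = (\epsilon_2, \dots, \epsilon_n) \in \{\pm 1\}^{n - 1}$, put $L(\epsilon) = \lambda + \sum_{i \geq 2} \epsilon_i\varphi_i$. Suppose that
\begin{equation} \label{eq between}
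\min_\epsilon \|L(\epsilon)\| \leq \|\varphi_1\| \leq \max_\epsilon \|L(\epsilon)\|.
\end{equation}
Then there are $u_1, \dots, u_n \in S^2$ with $W(\exp(\theta_1 u_1), \dots, \exp(\theta_n u_n)) = \cos\lambda$.
\end{prop}

\begin{proof}
Define an equivariant map $f : B^n \to S^3$ by
\begin{equation*}
f(v_1, \dots, v_n) = (\cos\lambda) \, W(\exp(\theta_1 v_1), \dots, \exp(\theta_n v_n)).
\end{equation*}
The fixed points of $B^n$ are the points $s\qi$ with $s \in [-1, 1]^n$, and we have $f(s\qi) = \exp((\lambda + \sum_i s_i\varphi_i)\qi)$.

Suppose that $f$ omits the value $1$ on $(S^2)^n$. The map $-\exp$ is an equivariant homeomorphism from the open ball of radius $\pi$ in $E$ onto $S^3 \smallsetminus \{1\}$. So on $(S^2)^n$ we may write $f = -\exp h$, where $h : (S^2)^n \to E$ is continuous and equivariant with $|h| < \pi$. Extend $h$ continuously and equivariantly to $B^n$ by the formula
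\begin{equation*}
h(r_1 u_1, \dots, r_n u_n) = r_1 \cdots r_n \, h(u_1, \dots, u_n) \qquad (0 \leq r_i \leq 1, \ u_i \in S^2).
\end{equation*}
Then $F := -f \cdot \exp(-h)$ is an equivariant map $B^n \to S^3$ which is identically $1$ on $(S^2)^n$.

By equivariance we have $h(s\qi) = \eta(s)\qi$ for a continuous real function $\eta$ on $[-1, 1]^n$. Thus $F(s\qi) = \exp(\psi(s)\qi)$, where
\begin{equation*}
\psi(s) = \lambda + \sum_i s_i\varphi_i - (\pi + \eta(s)).
\end{equation*}
At a vertex $s \in \{\pm 1\}^n$, we have $\psi(s) \in 2\pi\zz$ and $0 < \pi + \eta(s) < 2\pi$. For such $s$, it follows that
\begin{equation} \label{eq vertices}
\lambda + \sum_i s_i\varphi_i \notin 2\pi\zz \qquad \text{and} \qquad \frac{\psi(s)}{2\pi} = \Big\lfloor \frac{\lambda + \sum_i s_i\varphi_i}{2\pi} \Big\rfloor.
\end{equation}

Identify $B / S^2$ equivariantly with $S^3$ through $v \mapsto \exp(\pi v)$. For each $u \in (S^2)^{n - 1}$, the map $v \mapsto F(v, u)$ is constant on $S^2$ and so induces a map $S^3 \to S^3$. Its degree $\Delta$ does not depend on $u$, because $(S^2)^{n - 1}$ is path-connected. For $u = \epsilon\qi$ this map is equivariant, so Lemma \ref{lemma degree} and (\ref{eq vertices}) give
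\begin{equation} \label{eq Delta}
\Delta = \frac{\psi(1, \epsilon) - \psi(-1, \epsilon)}{2\pi} = \Big\lfloor \frac{L(\epsilon) + \varphi_1}{2\pi} \Big\rfloor - \Big\lfloor \frac{L(\epsilon) - \varphi_1}{2\pi} \Big\rfloor
\end{equation}
for every $\epsilon$.

Write $\varphi_1 = 2\pi k + \sigma\alpha$ with $k \in \zz$, $\sigma \in \{\pm 1\}$ and $\alpha = \|\varphi_1\|$. By (\ref{eq vertices}), neither of the numbers $L(\epsilon) \pm \alpha$ lies in $2\pi\zz$, so $\|L(\epsilon)\| \neq \alpha$. Equation (\ref{eq Delta}) now says that $\Delta = 2k + \sigma\nu(\epsilon)$, where $\nu(\epsilon)$ is the number of multiples of $2\pi$ in the interval $(L(\epsilon) - \alpha, L(\epsilon) + \alpha)$. This number is $1$ if $\|L(\epsilon)\| < \alpha$ and $0$ if $\|L(\epsilon)\| > \alpha$. Both cases occur by (\ref{eq between}), which contradicts the fact that $\Delta$ is independent of $\epsilon$.
\end{proof}

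Three well-chosen angles are enough to guarantee (\ref{eq between}), whatever the others may be.

\begin{cor} \label{cor three angles}
In the notation of Proposition \ref{prop solving}, suppose that $\|\varphi_i\| \in [\frac{\pi}{3}, \frac{2\pi}{3}]$ for at least three indices $i$. Then there are $u_1, \dots, u_n \in S^2$ with $W(\exp(\theta_1 u_1), \dots, \exp(\theta_n u_n)) = 1$.
\end{cor}

\begin{proof}
Put $\alpha_i = \|\varphi_i\|$ and $\gamma_i = \min\{\alpha_i, \pi - \alpha_i\}$. After renumbering, we may assume that $\frac{\pi}{2} \geq \gamma_1 \geq \gamma_2 \geq \gamma_3 \geq \frac{\pi}{3}$. Take $\lambda = 0$ and fix $\epsilon_i = 1$ for $i \geq 4$.

Modulo $2\pi$, the set $\{\pm\varphi_i\}$ is either $\{\pm\gamma_i\}$ or $\{\pi \pm \gamma_i\}$. So as $\epsilon_2, \epsilon_3$ vary, $L(\epsilon)$ runs through the points $c \pm \gamma_2 \pm \gamma_3$ of $\rr / 2\pi\zz$, for some constant $c$. The gaps between consecutive points have lengths
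\begin{equation*}
2\gamma_3, \qquad 2(\gamma_2 - \gamma_3), \qquad 2\gamma_3, \qquad 2\pi - 2(\gamma_2 + \gamma_3).
\end{equation*}
The last of these is at most $\frac{2\pi}{3}$, so all four are at most $2\gamma_1$. Therefore every closed arc of length at least $2\gamma_1$ contains one of the points. Applying this to the arcs $[-\alpha_1, \alpha_1]$ and $[\alpha_1, 2\pi - \alpha_1]$ gives (\ref{eq between}).
\end{proof}

\subsection{Factors which survive in finite quotients} \label{sec 2 survive}

We return to the group $G$ in (\ref{eq G}), and we write $R$ for the intersection of its finite-index normal subgroups. The next statement is essentially \cite[Theorem 1.2]{chinyere}. We derive it from Proposition \ref{prop solving} because we need it for $G / R$ as well as for $G$.

\begin{prop} \label{prop survive}
Suppose that all the orders $m_i$ are finite. Then $C_i$ embeds in $G / R$ if $i \notin \supp(w)$, and every $C_i$ embeds in $G / R$ if $\#\supp(w) \geq 3$. In particular, at most two factors fail to embed in $G / R$.
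\end{prop}

\begin{proof}
If $i \notin \supp(w)$, the retraction $\Gamma \to C_i$ kills $w$, which proves the first claim. For the second, it is enough after renumbering to show that $C_1$ embeds when $1, 2, 3 \in \supp(w)$. By killing the other generators, we may assume that $n = 3$.

Write $e_i / m_i = e_i' / d_i$ in lowest terms, so that $d_i \geq 2$ and $d_i \mid m_i$. For $i = 2, 3$, let $l_i = \lfloor d_i / 2 \rfloor$, so that $l_i / d_i \in [\frac{1}{3}, \frac{1}{2}]$. Let
\begin{equation*}
l_1 = \begin{cases}
1 & \text{if } d_1 = 2, \\
(d_1 - 1) / 2 & \text{if } d_1 \text{ is odd}, \\
d_1 / 2 - 1 & \text{if } d_1 \equiv 0 \pmod 4, \\
d_1 / 2 - 2 & \text{if } d_1 \equiv 2 \pmod 4 \text{ and } d_1 \geq 6.
\end{cases}
\end{equation*}
Then $l_1$ is prime to $d_1$, and $l_1 / d_1 \in [\frac{1}{6}, \frac{1}{2}]$. Choose integers $k_i$ with $k_i e_i' \equiv l_i \pmod{d_i}$. Since $(\zz / m_1)^\times \to (\zz / d_1)^\times$ is surjective, we may take $k_1$ prime to $m_1$.

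Set $\theta_i = \pi k_i / m_i$ and $\beta_i = \pi l_i / d_i$. Then $\varphi_i = e_i\theta_i = \beta_i + \pi t_i$ for some $t_i \in \zz$, and
\begin{equation} \label{eq triangle}
|\beta_2 - \beta_3| \leq \beta_1 \leq \beta_2 + \beta_3 \leq \pi.
\end{equation}
Choose $\lambda \in \{0, \pi\}$ congruent to $\pi(t_1 + t_2 + t_3)$ modulo $2\pi$, so that $L(\epsilon) \equiv \pi t_1 + \epsilon_2\beta_2 + \epsilon_3\beta_3$. If $t_1$ is even, (\ref{eq between}) follows directly from (\ref{eq triangle}). If $t_1$ is odd, it follows from (\ref{eq triangle}) and the identity $\|x + \pi\| = \pi - \|x\|$.

Proposition \ref{prop solving} now provides elements $x_i = \exp(\theta_i u_i)$ with $x_i^{m_i} = \pm 1$ and $W(x_1, x_2, x_3) = \pm 1$. They define a homomorphism $G \to \SO(3)$, which is injective on $C_1$ because $k_1$ is prime to $m_1$. Finitely generated linear groups are residually finite by Malcev's theorem, so this homomorphism kills $R$.
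\end{proof}

\section{Cocycles and the number of generators} \label{sec 3}

We begin with a reduction which will be used several times.

\begin{rmk} \label{rmk quotients}
Let $A_1, \dots, A_n$ be groups with surjections $A_i \to C_i$ onto nontrivial cyclic groups. Then every one-relator quotient of $A_1 * \dots * A_n$ maps onto a one-relator quotient of $C_1 * \dots * C_n$. A lower bound for $\hat{d}$ passes from a quotient to the whole group, and so does the existence of a finite-index subgroup mapping onto a given group. In proving such statements we may therefore replace each factor by a nontrivial cyclic quotient.
\end{rmk}

\subsection{The defect of a module} \label{sec 3 defect}

In this subsection the orders $m_i$ are finite. A \emph{module} will mean a nonzero finite-dimensional representation of $G$ over some field.

\begin{dfn} \label{dfn defect}
Let $V$ be a module, and let $N_i$ be the operator $1 + a_i + \dots + a_i^{m_i - 1}$ on $V$. The \emph{defect} of $V$ is
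\begin{equation*}
\delta(V) = \frac{1}{\dim V} \sum_{i = 1}^n \rk(N_i).
\end{equation*}
\end{dfn}

We have $N_i = 0$ in two situations. The first is when $a_i$ does not have the eigenvalue $1$, because $(a_i - 1) N_i = 0$. The second is when $a_i$ acts trivially and the characteristic of the field divides $m_i$.

\begin{prop} \label{prop cocycles}
For every module $V$, we have $\hat{d}(G) \geq n - 1 - \delta(V)$.
\end{prop}

\begin{proof}
Choose a basis of $V$. The matrix entries of the elements of $G$ lie in a finitely generated subring of the field, and the quotient of this ring by a maximal ideal is a finite field. Reduction modulo that ideal gives a module of the same dimension, and it cannot increase the rank of any $N_i$. So we may assume that the field is finite.

Let $Z$ be the vector space of cocycles, that is, of maps $c : G \to V$ with $c(gh) = c(g) + g c(h)$. Cocycles correspond to homomorphisms $G \to V \rtimes \GL(V)$ which lift the given representation. A tuple $(v_1, \dots, v_n) \in V^n$ is the tuple of values at $a_1, \dots, a_n$ of a cocycle $c$ on $\Gamma$ if and only if $N_i v_i = 0$ for all $i$. Since $w$ acts trivially on $V$, this cocycle descends to $G$ if and only if $c(w) = 0$, which imposes at most $\dim V$ linear conditions. Hence
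\begin{equation} \label{eq dim Z}
\dim Z \geq (n - 1 - \delta(V)) \dim V.
\end{equation}

The set $Z$ is finite, so the image $Q$ of $G$ in $\prod_{c \in Z} (V \rtimes \GL(V))$ is a finite group, and every $c \in Z$ factors through a cocycle on $Q$. A cocycle is determined by its values on a generating set, so $\dim Z \leq d(Q) \dim V$. Comparing this with (\ref{eq dim Z}) completes the proof.
\end{proof}

\subsection{The type of a relator and the lower bound} \label{sec 3 bound}

By Remark \ref{rmk quotients}, the essential case is that of prime orders. There our choice of module depends only on the following data.

\begin{dfn} \label{dfn type}
Suppose that every $m_i$ is prime. Let $I$ be the set of indices $i \in \supp(w)$ for which $m_i$ is odd. If the sum $\sum_{m_i = 2} e_i$ is even, put $J = I$. If it is odd, choose an index $j$ with $m_j = 2$ and $e_j$ odd, and put $J = I \cup \{j\}$. The \emph{type} of $w$ is the multiset of primes $\{m_i\}_{i \in J}$.
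\end{dfn}

We can now state our main theorem.

\begin{thm} \label{thm rank}
Let $G$ be a one-relator product of $n$ nontrivial cyclic groups.
\begin{enumerate}[(a)]
\item We have $d(G) \geq \hat{d}(G) \geq n - 2$.
\item Suppose that the factors have prime orders, and that the type of the relator is neither a pair of distinct primes nor $\{2, 3, 5\}$. Then we have $\hat{d}(G) \geq n - 1$.
\end{enumerate}
\end{thm}

The proof uses two constructions of modules of small defect. In both of them we assume that every $m_i$ is prime.

\begin{lemma} \label{lemma quaternion module}
If $\#I \geq 3$, then there is a $2$-dimensional complex module of defect $0$.
\end{lemma}

\begin{proof}
For $i \notin I$, put $k_i = 1$. For $i \in I$, the exponent $e_i$ is invertible modulo $m_i$, so we may choose $k_i$ with $k_i e_i \equiv \lfloor m_i / 3 \rfloor \pmod{m_i}$. In both cases $k_i$ is prime to $m_i$. Set $\theta_i = 2\pi k_i / m_i$.

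Every odd prime $p$ satisfies $p / 6 \leq \lfloor p / 3 \rfloor \leq p / 3$, so $\|e_i\theta_i\| \in [\frac{\pi}{3}, \frac{2\pi}{3}]$ for all $i \in I$. By Corollary \ref{cor three angles}, there are elements $x_i = \exp(\theta_i u_i) \in \SU(2)$ with $W(x_1, \dots, x_n) = 1$. They satisfy $x_i^{m_i} = 1$, so they make $\cc^2$ into a module. The eigenvalues of $x_i$ are nontrivial $m_i$th roots of unity (in particular $x_i = -1$ when $m_i = 2$), and so every $N_i$ vanishes.
\end{proof}

\begin{lemma} \label{lemma twist}
Let $U$ be a module over an algebraically closed field, on which $a_i$ acts trivially for all $i \notin J$. Then there is a module $V$ with
\begin{equation*}
\delta(V) = \frac{1}{\dim U} \sum_{i \in J} \rk(N_i |_U).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\ell \geq 0$ be the characteristic of the field. Define a character $\chi$ of $\Gamma$ by setting $\chi(a_i) = 1$ if $i \in J$ or $m_i = \ell$, and letting $\chi(a_i)$ be a primitive $m_i$th root of unity otherwise.

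We claim that $\chi(w) = \prod_i \chi(a_i)^{e_i}$ equals $1$. If $i \notin J$ and $m_i$ is odd, then $m_i \mid e_i$. For the indices $i \notin J$ with $m_i = 2$, the values $\chi(a_i)$ all equal $-1$ in the field, and the sum of the corresponding exponents is even by the definition of $J$. This proves the claim, so $V := U \otimes \chi$ is a module.

For $i \notin J$, either $a_i$ acts on $V$ as a scalar different from $1$, or it acts trivially and $m_i = \ell$. In both cases $N_i$ vanishes on $V$. For $i \in J$, the element $a_i$ acts on $V$ as it does on $U$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm rank})]
By Remark \ref{rmk quotients}, we may assume that every $m_i$ is prime. Since $\hat{d}(G)$ is an integer, Proposition \ref{prop cocycles} gives $\hat{d}(G) \geq n - 1$ if some module has defect less than $1$, and $\hat{d}(G) \geq n - 2$ if some module has defect less than $2$.

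If $\#I \geq 3$, then Lemma \ref{lemma quaternion module} provides a module of defect $0$. Otherwise the type contains at most two odd primes and at most one copy of $2$, counted with multiplicity. This leaves four cases, and in each of them we apply Lemma \ref{lemma twist}.

Suppose first that the type is empty, or that all of its members equal one prime $p$. Let $U$ be the trivial $1$-dimensional module in characteristic $p$ (in any characteristic if the type is empty). We obtain defect $0$.

Suppose next that the type is $\{p, q\}$ with $p \neq q$. The same module $U$ in characteristic $p$ now gives defect $1$.

Suppose that the type is $\{2, p, p\}$ with $p$ odd, and number the generators so that $I = \{1, 2\}$. Let $\zeta$ be a primitive $p$th root of unity in $\overline{\ff}_2$. Let $U$ be $1$-dimensional over $\overline{\ff}_2$, with $a_1$ acting as $\zeta^{e_2}$, with $a_2$ acting as $\zeta^{-e_1}$, and with the other generators acting trivially. Then $w$ acts trivially, so $U$ is a module. We have $N_1 = N_2 = 0$ because $p \nmid e_1 e_2$. The operator for the third index in $J$ vanishes because the characteristic is $2$. We obtain defect $0$.

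Finally, suppose that the type is $\{2, p, q\}$ with $p, q$ distinct odd primes. Killing the generators $a_i$ with $i \notin J$ turns $G$ into a one-relator product of three cyclic groups whose relator has full support. By Proposition \ref{prop survive}, this group has a finite quotient $Q$ in which all three factors embed. Let $U = \cc[Q]$. This is a free module over $\cc[C_i]$ for $i \in J$, so $N_i$ has rank $\#Q / m_i$ on it. We obtain defect $\frac{1}{2} + \frac{1}{p} + \frac{1}{q}$. This equals $\frac{31}{30}$ if $\{p, q\} = \{3, 5\}$, and it is at most $\frac{41}{42}$ otherwise.

In every case the defect is less than $2$, which proves (a). It is less than $1$ except for the types excluded in (b), which proves (b).
\end{proof}

\begin{rmk} \label{rmk exceptional types}
Every pair of distinct primes must be excluded in part (b), as the relator $a_1 a_2$ shows. We do not know whether the exclusion of $\{2, 3, 5\}$ is necessary.
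\end{rmk}

\subsection{Special cases of the lower bound} \label{sec 3 special cases}

Restricting Theorem \ref{thm rank} to relators of the form (\ref{eq F-type}) gives the estimate mentioned in \S\ref{sec 1 background}.

\begin{cor} \label{cor F-type}
Every group $G$ of F-type on $n$ generators satisfies $n - 2 \leq d(G) \leq n$.
\end{cor}

Howie \cite{howie} used his theorem to bound the number of summands obtainable by surgery on a knot in the $3$-sphere. The same passage from groups to manifolds now gives a bound for knots in any closed $3$-manifold.

\begin{cor} \label{cor surgery}
Let $M$ be a closed connected orientable $3$-manifold. Suppose that Dehn surgery on a knot in $M$ yields $M' = M_1 \# \cdots \# M_n$, where $H_1(M_i; \zz) \neq 0$ for all $i$. Then $\hat{d}(\pi_1(M)) \geq n - 2$. In particular, the Heegaard genus of $M$ is at least $n - 2$.
\end{cor}

\begin{proof}
Let $X$ be the exterior of the knot, and let $\mu, \mu' \in \pi_1(X)$ represent the slopes whose fillings give $M$ and $M'$. The group $\pi_1(X) / \ncl{\mu, \mu'}$ is a quotient of $\pi_1(M)$. It is also a one-relator quotient of $\pi_1(M') = \pi_1(M_1) * \dots * \pi_1(M_n)$. Each $\pi_1(M_i)$ has a nontrivial cyclic quotient, so Remark \ref{rmk quotients} and Theorem \ref{thm rank}(a) apply.
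\end{proof}

\begin{rmk} \label{rmk Seifert}
The bound on $\hat{d}(\pi_1(M))$ is attained for every even $n \geq 4$. Let $M$ be Seifert fibered over the sphere with $n$ exceptional fibers, one of odd multiplicity and the rest of multiplicity $2$. Surgery on a regular fiber along the fiber slope gives a connected sum of $n$ lens spaces, and Boileau and Zieschang \cite{bz} showed that $\pi_1(M)$ has rank $n - 2$.
\end{rmk}

\section{Subgroups of finite index} \label{sec 4}

We turn to Question \ref{question large}. When all the factors embed in a finite quotient, one can argue as in \cite{bms, fhr}: compute the deficiency of the kernel, and apply the theorem of Baumslag and Pride \cite{bp} that a group of deficiency at least $2$ is large. For an arbitrary relator, up to two factors may fail to embed, and discarding them would lose the sharp threshold. We keep one of them by working modulo a prime which divides the order of its kernel.

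\subsection{Homology growth and largeness} \label{sec 4 large}

Our result is the following.

\begin{thm} \label{thm large}
Let $G$ be a one-relator product of $n \geq 4$ nontrivial cyclic groups.
\begin{enumerate}[(a)]
\item Some finite-index subgroup of $G$ maps onto $\zz$.
\item The group $G$ is large, except possibly when $n = 4$ and at least two of the factors have order $2$.
\item If the factors are finite and $G$ is not large, then either all four factors have order $2$ or $G / R$ is infinite dihedral.
\end{enumerate}
\end{thm}

For a finitely generated group $H$ and a prime $p$, write $d_p(H) = \dim H_1(H; \ff_p)$. The \emph{derived $p$-series} of $H$ is given by $H_0 = H$ and $H_{j + 1} = [H_j, H_j] H_j^p$. Its terms are characteristic subgroups of finite index, and $H_j / H_{j + 1}$ is an elementary abelian $p$-group of rank $d_p(H_j)$. We use the following case of Lackenby's criterion for largeness.

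\begin{thm}[{\cite[Theorem 1.15]{lackenby}}] \label{thm Lackenby}
Let $H$ be a finitely presented group with derived $p$-series $(H_j)_{j \geq 0}$. If $\inf_j d_p(H_j) / [H : H_j] > 0$, then $H$ is large.
\end{thm}

The next lemma supplies the homology.

\begin{lemma} \label{lemma homology}
Suppose that all the orders $m_i$ are finite. Let $H \lhd G$ have finite index $t$, and let $o_i$ be the order of $a_i$ in $G / H$. For a prime $p$, put
\begin{equation} \label{eq kappa}
\kappa_p = n - 2 - \sum_{i \, : \, p \, \nmid \, m_i / o_i} \frac{1}{o_i}.
\end{equation}
Then $d_p(H) \geq 1 + t\kappa_p$. If $o_i = m_i$ for all $i$, then $H$ has a finite presentation in which the number of generators minus the number of relators is $1 + t(n - 2 - \sum_i 1 / m_i)$.
\end{lemma}

\begin{proof}
Let $\tilde{H}$ be the preimage of $H$ in $\Gamma$. View $\Gamma$ as the fundamental group of a star of groups with $n$ edges, with the groups $C_i$ at the leaves and with trivial groups elsewhere. The quotient of the Bass--Serre tree by $\tilde{H}$ has $nt$ edges and $t + \sum_i t / o_i$ vertices. Therefore $\tilde{H}$ is the free product of a free group of rank
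\begin{equation*}
r = 1 + t\Big(n - 1 - \sum_i \frac{1}{o_i}\Big)
\end{equation*}
and, for each $i$, of $t / o_i$ cyclic groups of order $m_i / o_i$.

The element $w$ lies in $\tilde{H}$, and its normal closure in $\Gamma$ is the normal closure in $\tilde{H}$ of its conjugates by $t$ coset representatives. So $H$ is obtained from $\tilde{H}$ by adding $t$ relators, and
\begin{equation*}
d_p(H) \geq r + \sum_{i \, : \, p \, \mid \, m_i / o_i} \frac{t}{o_i} - t = 1 + t\kappa_p.
\end{equation*}
If $o_i = m_i$ for all $i$, then $\tilde{H}$ is free, and $H$ has a presentation with $r$ generators and $t$ relators.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm large})]
For (a) and (b), Remark \ref{rmk quotients} allows us to replace each infinite factor by its quotient of order $3$. So we assume that all the factors are finite.

Let $o_i$ be the order of $a_i$ in $G / R$. There is a finite-index normal subgroup $H \lhd G$ such that each $a_i$ has order $o_i$ in $G / H$. For any prime $p$, the terms $H_j$ of the derived $p$-series of $H$ are finite-index normal subgroups of $G$. They lie between $R$ and $H$, so $a_i$ has order $o_i$ in every $G / H_j$. Lemma \ref{lemma homology} gives
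\begin{equation} \label{eq growth}
d_p(H_j) \geq 1 + \kappa_p [G : H_j] \qquad \text{for all } j \geq 0,
\end{equation}
where $\kappa_p$ does not depend on $j$. Since $H$ is finitely presented, Theorem \ref{thm Lackenby} shows that $G$ is large if $\kappa_p > 0$ for some prime $p$. All three assertions hold in that case, so we assume from now on that $\kappa_p \leq 0$ for every $p$.

Suppose first that $o_i = m_i$ for all $i$. Then
\begin{equation*}
0 \geq \kappa_p = n - 2 - \sum_i \frac{1}{m_i} \geq \frac{n - 4}{2} \geq 0.
\end{equation*}
This forces $n = 4$ and $m_i = 2$ for all $i$. By Lemma \ref{lemma homology}, the group $H$ has a presentation with one more generator than relators, and so it maps onto $\zz$.

Now suppose that some factor fails to embed in $G / R$. By Proposition \ref{prop survive}, we may number the factors so that $o_1 < m_1$ and $o_i = m_i$ for $i \geq 3$. Let $p$ be a prime dividing $m_1 / o_1$. The index $1$ does not occur in the sum in (\ref{eq kappa}), so
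\begin{equation*}
0 \geq \kappa_p \geq n - 2 - \frac{1}{o_2} - \sum_{i \geq 3} \frac{1}{m_i} \geq n - 3 - \frac{n - 2}{2} = \frac{n - 4}{2} \geq 0.
\end{equation*}
Equality holds throughout. Thus $\kappa_p = 0$, $n = 4$, $m_3 = m_4 = 2$ and $o_2 = 1$. In particular $o_2 < m_2$, and the same argument with the indices $1$ and $2$ exchanged gives $o_1 = 1$.

It follows that $G / R$ is generated by two involutions. By (\ref{eq growth}) we have $d_p(H_j) \geq 1$ for all $j$, so the series $(H_j)$ is strictly decreasing and $G / R$ is infinite. Hence $G / R$ is infinite dihedral, and a subgroup of index $2$ in $G$ maps onto $\zz$.
\end{proof}

\subsection{Examples} \label{sec 4 examples}

We close by applying the theorems to a family of perfect groups and by showing that the bounds cannot be improved.

\begin{ex} \label{ex perfect}
Let $(m_1, \dots, m_5) = (2, 3, 5, 7, 11)$, and let $W = a_1 a_2 a_3 a_4 a_5 \, c$, where $c$ is any product of commutators. The group $G$ is perfect, and $I = \{2, 3, 4, 5\}$. The proof of Lemma \ref{lemma quaternion module} produces a representation in $\SU(2)$ with angles
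\begin{equation*}
(\theta_1, \dots, \theta_5) = \Big(\pi, \frac{2\pi}{3}, \frac{2\pi}{5}, \frac{4\pi}{7}, \frac{6\pi}{11}\Big).
\end{equation*}
For every choice of $c$, the group $G$ therefore has a finite quotient which needs at least $4$ generators. It is also large, by Theorem \ref{thm large}.
\end{ex}

\begin{ex} \label{ex rank sharp}
Let $m_1, m_2$ be distinct primes and let $W = a_1 a_2$. Then $G = C_3 * \dots * C_n$, so Theorem \ref{thm rank}(a) is sharp for every $n \geq 2$. When the factors are finite, every module in characteristic $0$ has defect at least $2$, and Proposition \ref{prop cocycles} gives at best $n - 3$ for such modules. This is why the proof needs positive characteristic.

The exceptional groups of \cite{prz} attain the bound with no collapse of the factors. Let $n \geq 4$ be even, let $m_1 = \dots = m_{n - 1} = 2$, let $m_n = q$ be an odd prime, and let $W = a_1 \cdots a_n$. The type is $\{2, q\}$. The subgroup generated by the $n - 2$ elements $a_1 a_2, \dots, a_1 a_{n - 1}$ contains every word of even length in $a_1, \dots, a_{n - 1}$. It therefore contains $(a_1 \cdots a_{n - 1})^2 = a_n^{-2}$, and hence $a_n$ and the word $a_1 \cdots a_{n - 1}$ of odd length. So it is all of $G$. These groups are of F-type, and thus the lower bound in Corollary \ref{cor F-type} is sharp as well.
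\end{ex}

\begin{ex} \label{ex large sharp}
For $n = 3$, the orders $(2, 3, 5)$ and the relator $a_1 a_2 a_3$ give the alternating group of order $60$. So the hypothesis $n \geq 4$ in Theorem \ref{thm large} is needed.

For $n = 4$, the orders $(2, 2, 2, 2)$ and the relator $a_1 a_2 a_3 a_4$ give a group containing $\zz^2$ with index $2$. The orders $(3, 5, 2, 2)$ and the relator $a_1 a_2$ give the infinite dihedral group. Neither group is large, so both exceptions in Theorem \ref{thm large}(c) occur, and $5$ is the least number of factors which guarantees largeness.
\end{ex}

\end{document}
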